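\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\CC{{\mathcal C}}
\def\CM{{\mathcal M}}
\def\CR{{\mathcal R}}
\def\CX{{\mathcal X}}
\def\CY{{\mathcal Y}}
\def\PP{{\mathsf P}}
\def\<{\langle}
\def\>{\rangle}

\title[Small waves in anisotropic media]{The lifespan of small waves in three dimensional anisotropic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study symmetrizable hyperbolic systems on $\R^3$ with quadratic nonlinearities. The wave surfaces are analytic and positively curved, but they may cross or touch, and no rotational symmetry is assumed. Uniaxial crystal optics is an example. From Kato smoothness near a threshold, we derive a Keel--Smith--Sogge type inequality on moving planes. It implies that solutions with smooth, compactly supported data of size $\delta$ live longer than every power of $1/\delta$. For semilinear systems, we prove almost global existence. The lifespan is then at least $\exp (c \delta^{-1/2})$, and the optimal bound $\exp (c/\delta)$ holds when the wave surfaces are in general position.
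\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the lifespan of small solutions of quadratic hyperbolic systems in three space dimensions, when the speed of propagation depends on the direction. We obtain long time existence for quasilinear systems and almost global existence for semilinear ones. The isotropic case is well understood. For the wave equation with data of size $\delta$, John \cite{Jo83} showed that the lifespan exceeds every power of $1/\delta$, and John and Klainerman \cite{JK} improved this to $e^{c/\delta}$. The last bound is attained by $\Box u = (\partial_t u)^2$ (see John \cite{Jo81} and Zhou \cite{Zh}). It was extended to isotropic elasticity by John \cite{Jo88} and by Klainerman and Sideris \cite{KS}.

Keel, Smith and Sogge \cite{KSS} base almost global existence on the inequality
\begin{equation} \label{kss}
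\int_0^T \big\Vert \< x \>^{-1/2} e^{-it\vert D \vert} f \big\Vert_{L^2}^2 \, dt \lesssim \ln (2+T) \Vert f \Vert_{L^2}^2 .
\end{equation}
They place both factors of the nonlinearity in this weighted space, and the weights come from a Sobolev inequality involving the rotations. All the proofs of almost global existence quoted above use the rotations. In an anisotropic medium there are several light cones, and in general the scaling field $S = t\partial_t + x \cdot \nabla$ is the only weighted vector field that they share.

The problem of extending the small data theory to such media goes back to Klainerman (see the introduction of \cite{Wa}). Liess \cite{Li} obtains global solutions in crystal optics for nonlinearities of higher order. Anderson \cite{An} treats a cubic system in dimension two with transversal cones, using $S$ and bilinear energy estimates. X.~Wang \cite{Wa} constructs global solutions for a specific three dimensional system modelled on uniaxial crystals. Klainerman and X.~Wang \cite{KW} derive decay estimates from the commutation with $S$ alone and apply them to cubic systems. For general quadratic terms and intersecting cones, we know of no lower bound in the literature better than a fixed power of $1/\delta$, such as follows from the $L^p$--$L^q$ method of Klainerman and Ponce \cite{KP}.

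Like Bony and H\"afner \cite{BH}, we use Kato smoothness. They deduce estimates of type \eqref{kss} from Mourre estimates \cite{Mo} and Kato smoothness \cite{Ka}. Near the threshold $0$, where the Mourre estimate degenerates, they decompose dyadically, keep track of the loss on each piece, and compensate for it with the spatial weight. A similar balance appears here at other thresholds. A wave $e^{-it\lambda (D)} f$, seen from the moving plane $x \cdot \omega = ct$, has Hamiltonian $H = \lambda (D) - c \, \omega \cdot D$, and
\begin{equation} \label{mourre}
i [ H , x \cdot \omega ] = \omega \cdot \nabla \lambda (D) - c .
\end{equation}
This commutator vanishes on the rays which graze the plane. Where its size is $2^{-j}$, Kato smoothness loses a factor $2^j$, but the corresponding directions have measure $O(2^{-j})$. We thus get a version of \eqref{kss} on planes. Since the Radon transform of a product is bounded by the $L^2$ norms of its factors on planes, this version can be used in the nonlinear problem without any rotation.

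We turn to the statements. The unknown $U$ takes values in $\R^n$ and solves
\begin{equation} \label{NL}
\left\{ \begin{aligned}
&\partial_t U + \sum_{j=1}^3 A_j (U) \partial_j U = Q(U) , \\
&U_{\vert_{t=0}} = U_0 ,
\end{aligned} \right.
\end{equation}
where $A_j$ and $Q$ are smooth near $0$ and $Q(U) = O(\vert U \vert^2)$. We suppose that there is a smooth, symmetric, positive definite matrix $A_0 (U)$ such that
\begin{equation} \tag{H1} \label{H1}
A_0 (U) A_j (U) \text{ is symmetric for } j=1,2,3 .
\end{equation}
We allow a constraint $\CC (\partial ) U = 0$, where $\CC (\xi ) = \sum \xi_j \CC_j$ and the $\CC_j$ are constant real matrices, possibly rectangular or zero. It is preserved by the flow provided that
\begin{equation} \tag{H2} \label{H2}
\CC (\partial ) \Big( \sum_j A_j (V) \partial_j V - Q(V) \Big) = 0 \text{ for every small smooth function } V(x) .
\end{equation}
Put $A(\xi ) = \sum \xi_j A_j (0)$. We assume that there are finitely many real analytic functions $\lambda_k : \R^3 \setminus \{ 0 \} \to \R$, positively homogeneous of degree one, such that for all $\xi \neq 0$
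\begin{equation} \tag{H3} \label{H3}
\ker \CC (\xi ) \subset \sum_k \ker \big( A(\xi ) - \lambda_k (\xi ) \big) \quad \text{and} \quad \nabla^2 \lambda_k (\xi ) \text{ is definite on } \xi^{\perp} .
\end{equation}
The $\lambda_k$ may coincide on arbitrary sets, and the eigenprojections need not be continuous. The sets $\Sigma_k = \nabla \lambda_k (\SS^2 )$ are the wave surfaces. For one statement we ask that, whenever $\Sigma_i \neq \Sigma_j$,
\begin{equation} \tag{H4} \label{H4}
\Sigma_i \text{ and } \Sigma_j \text{ are nowhere tangent, and no arc of } \Sigma_i \cap \Sigma_j \text{ lies in a plane.}
\end{equation}
The system is called semilinear if the $A_j$ are constant and $Q$ is a quadratic form.

\begin{theorem}\sl \label{main}
Assume \eqref{H1}, \eqref{H2} and \eqref{H3}. Let $U_0 \in C_0^\infty (\R^3 )$ be supported in the unit ball, with $\CC (\partial ) U_0 = 0$.

$i)$ For every integer $\kappa \geq 1$ there is $\delta_\kappa > 0$ with the following property. If $N = 32 \kappa + 2$ and $\Vert U_0 \Vert_{H^N} \leq \delta \leq \delta_\kappa$, then \eqref{NL} has a unique solution $U \in C^\infty ( [0,T] \times \R^3 )$ with
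\begin{equation*}
T = \delta^{-\kappa} .
\end{equation*}

$ii)$ If the system is semilinear, there are $c , \delta_0 >0$ such that, for $\Vert U_0 \Vert_{H^4} \leq \delta \leq \delta_0$, the same conclusion holds with
\begin{equation*}
T = \exp ( c \delta^{-1/2} ) .
\end{equation*}

$iii)$ If in addition \eqref{H4} holds, one can take $T = \exp ( c / \delta )$ in $ii)$.
\end{theorem}

\begin{remark}\sl
$i)$ No condition is imposed on the quadratic terms. Part $i)$ applies to nonlinear optics in every uniaxial crystal and to weakly anisotropic hexagonal elasticity. Part $ii)$ applies to every system $\partial_t^2 u^a - \nabla \cdot G_a \nabla u^a = Q^a ( \partial_t u , \nabla u)$ with constant $G_a > 0$ and quadratic $Q^a$, and part $iii)$ applies to it for generic $G_a$. See Appendix \ref{app}.

$ii)$ The bound in $iii)$ cannot be improved, since $\Box u = (\partial_t u)^2$ satisfies all the hypotheses.

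$iii)$ We do not prove an exponential bound for quasilinear systems, and we do not claim that the exponent $1/2$ in $ii)$ is optimal. Media with conical points, such as biaxial crystals, do not satisfy \eqref{H3}.
\end{remark}

The quasilinear result rests on two linear estimates. For $\omega \in \SS^2$ and $p \in \R$, let $\PP_{p,\omega}$ be the plane $x \cdot \omega = p$, and let $\CR u (p,\omega ) = \int_{\PP_{p,\omega}} u$ be the Radon transform. We use the norms
\begin{gather*}
\Vert u \Vert_{\CR} = \sup_{p,\omega} \vert \CR u (p,\omega ) \vert , \qquad
\Vert u \Vert_{\CM} = \sup_{p,\omega} \Vert u \Vert_{L^2 (\PP_{p,\omega})} , \\
\Vert f \Vert_{\CY}^2 = \mathop{\rm ess\,sup}_{\omega \in \SS^2} \int_0^\infty \< \rho \>^2 \vert \widehat f (\rho \omega ) \vert^2 \rho^2 \, d\rho .
\end{gather*}
Observe that
\begin{equation} \label{prod}
\Vert u v \Vert_{\CR} \leq \Vert u \Vert_{\CM} \Vert v \Vert_{\CM} \quad \text{and} \quad \Vert u \Vert_{\CM} \lesssim \Vert u \Vert_{H^1} \lesssim \Vert u \Vert_{\CY} .
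\end{equation}
Our substitute for \eqref{kss} is the following.

\begin{theorem}\sl \label{lin1}
Let $\lambda$ be one of the functions in \eqref{H3}. Uniformly in $\omega \in \SS^2$, $c \in \R$ and $T>0$,
\begin{equation*}
\int_0^T \big\Vert e^{-it\lambda (D)} f \big\Vert_{L^2 (\PP_{ct,\omega})}^2 \, dt \lesssim \ln (2+T) \Vert f \Vert_{\CY}^2 .
\end{equation*}
\end{theorem}

Dilations turn this into an estimate at fixed time. Write $L = \partial_t + A(\partial )$ and $\Gamma^\beta = \partial_x^\alpha S^k$ for $\beta = (\alpha , k)$.

\begin{theorem}\sl \label{lin2}
Assume \eqref{H1} and \eqref{H3}, and fix $R>0$. Let $U \in C^\infty ([0,T] \times \R^3 )$ be supported in $\vert x \vert \leq R \< t \>$, with $LU = F$ and $\CC (\partial ) U = 0$. Then, for $1 \leq t \leq T$,
\begin{equation*}
\frac{t \Vert U(t) \Vert_{L^\infty} + t^{1/2} \Vert U(t) \Vert_{\CM}}{\ln^2 (2+t)} \lesssim \sum_{\vert \beta \vert \leq 3} \Big( \Vert \Gamma^\beta U (0) \Vert_{\CR} + t \Vert \Gamma^\beta F(t) \Vert_{\CR} + \int_0^t \Vert \Gamma^\beta F(s) \Vert_{\CR} \, ds \Big) .
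\end{equation*}
\end{theorem}

Section \ref{s2} contains two general lemmas. In Section \ref{s3} we measure the set of frequencies close to a threshold, for one wave and for two interacting waves. Theorems \ref{lin1} and \ref{lin2} are proved in Section \ref{s4}, and Theorem \ref{main} in Section \ref{s5}. The examples are checked in Appendix \ref{app}.

\section{The general setting} \label{s2}

The two lemmas of this section do not refer to the system \eqref{NL}. The first expresses Kato smoothness for a Fourier multiplier $\phi (D)$ on the line, with the position as conjugate operator and with the inverse of the Mourre constant $\vert \phi' \vert$ as a weight. Away from the threshold $\phi' = 0$, it is the classical identity used in \cite{KPV}.

\begin{lemma}\sl \label{kato}
There is an absolute constant $C$ such that, if $\phi \in C^1 (\R )$ has a monotone derivative, $\< \zeta \> g \in L^2 (\R )$ and $T>0$, then
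\begin{equation*}
\int_0^T \Big\vert \int_\R e^{-it\phi (\zeta )} g(\zeta ) \, d\zeta \Big\vert^2 dt \leq C \int_\R \frac{\< \zeta \>^2 \vert g(\zeta ) \vert^2}{\vert \phi' (\zeta ) \vert + 1/T} \, d\zeta .
\end{equation*}
\end{lemma}

\begin{proof}
The sets $I_\pm = \{ \pm \phi' > 1/T \}$ are intervals. Taking $\phi$ as a new variable and applying Plancherel's theorem, we find
\begin{equation*}
\int_\R \Big\vert \int_{I_\pm} e^{-it\phi} g \, d\zeta \Big\vert^2 dt = 2 \pi \int_{I_\pm} \frac{\vert g \vert^2}{\vert \phi' \vert} \, d\zeta .
\end{equation*}
By the Cauchy--Schwarz inequality, the remaining set $I_0$ contributes at most $\pi T \int_{I_0} \< \zeta \>^2 \vert g \vert^2 d\zeta$. On this set, $T \leq 2 ( \vert \phi' \vert + 1/T )^{-1}$.
\end{proof}

The second lemma bounds the volume of an energy shell, uniformly through the thresholds. Gradients, Hessians and critical points refer to the variable $\eta$, while $z$ is a parameter.

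\begin{lemma}\sl \label{level}
Let $\Psi (\eta , z)$ be real analytic near a compact set ${\mathcal K} \subset \R^3 \times \R^q$. Assume that one of the following holds at each point of ${\mathcal K}$ where $\nabla \Psi = 0$:

$a)$ the Hessian is definite on some plane;

$b)$ the Hessian is nondegenerate on some plane, and no arc of critical points of $\Psi (\cdot , z)$ passes through $\eta$.

\noindent
Then, uniformly in $z$, $\tau \in \R$ and $h>0$,
\begin{equation*}
\big\vert \{ \eta ; \ (\eta , z) \in {\mathcal K} , \ \vert \Psi (\eta , z) - \tau \vert \leq h \} \big\vert \lesssim h .
\end{equation*}
\end{lemma}

\begin{proof}
By compactness, we may work near one point $(\eta_0 , z_0 ) \in {\mathcal K}$. If $\nabla \Psi \neq 0$ there, we use $\Psi$ as a coordinate. Otherwise, we choose linear coordinates $\eta = (y , s) \in \R^2 \times \R$ in which the given plane is $s=0$. The Morse lemma with parameters \cite[Appendix C.6]{Ho} provides a local change of $y$, depending smoothly on $(s,z)$, after which
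\begin{equation*}
\Psi = \pm \vert y \vert^2 + g(s,z) \qquad \text{or} \qquad \Psi = y_1 y_2 + g(s,z) .
\end{equation*}
Here $g$ is the critical value of $\Psi$ with respect to $y$, so it is analytic. In the first case, each slice $s = \text{const}$ of our set has area at most $2 \pi h$.

In the second case we are in the situation $b)$. The function $g(\cdot , z_0 )$ is not constant, since otherwise $y=0$ would be an arc of critical points. Hence $\vert \partial_s^k g \vert \gtrsim 1$ near the base point, for some $k \geq 1$. This implies $\vert \{ s ; \ \vert g - \tau' \vert \leq r \} \vert \lesssim r^{1/k}$ for all $\tau'$ and $r$. The image of Lebesgue measure on $[-1,1]^2$ under $y_1 y_2$ has density $2 \ln_+ (1/\vert \cdot \vert )$. Our set therefore has volume at most a constant times
\begin{equation*}
\int_{\tau - h}^{\tau + h} \int \ln_+ \frac{1}{\vert \tau' - g(s,z) \vert} \, ds \, d\tau' \lesssim h . \qedhere
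\end{equation*}
\end{proof}

\section{The wave surfaces and the thresholds} \label{s3}

Let $\lambda$ be one of the $\lambda_k$. By Euler's identity and \eqref{H3}, the kernel of $\nabla^2 \lambda (\xi )$ is $\R \xi$. By connectedness, $\lambda$ is either convex or concave on $\R^3$. We will use some standard properties of support functions. The map $\nabla \lambda$ is a diffeomorphism from $\SS^2$ onto a strictly convex surface $\Sigma$, whose tangent plane at $\nabla \lambda (\xi )$ is $\xi^\perp$. Moreover, $\lambda (\xi ) = \max_{v \in \Sigma} v \cdot \xi$ in the convex case, and $\lambda (\xi ) = \min_{v \in \Sigma} v \cdot \xi$ in the concave case.

\subsection{Thresholds of one wave}

The first integral below sums the inverse of the commutator \eqref{mourre} over all directions.

\begin{lemma}\sl \label{one}
Fix $R>0$. Uniformly in $\omega \in \SS^2$, $c \in \R$, $\vert y \vert \leq R$ and $h>0$,
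\begin{align}
\int_{\SS^2} \frac{d\omega'}{\vert \omega \cdot \nabla \lambda (\omega' ) - c \vert + h} &\lesssim \ln (2 + 1/h) , \label{S1} \\
\int_{\SS^2} \frac{d\omega'}{\vert \lambda (\omega' ) - y \cdot \omega' \vert + h} &\lesssim \ln (2 + 1/h) . \label{S2}
\end{align}
\end{lemma}

\begin{proof}
We apply Lemma \ref{level} $a)$ on the shell $1 \leq \vert \eta \vert \leq 2$. The gradient of $\omega \cdot \nabla \lambda (\eta )$ is $\nabla^2 \lambda (\eta ) \omega$, which vanishes only if $\eta = \zeta \omega$. At such a point, homogeneity shows that the Hessian is $- \zeta^{-1} \nabla^2 \lambda (\eta )$, which is definite on $\eta^\perp$. The Hessian of $\lambda (\eta ) - y \cdot \eta$ is definite on $\eta^\perp$ everywhere.

Both functions are homogeneous. Consequently, in each of the two integrals, the set where the denominator is at most $2^{-j}$ has measure $O(2^{-j})$. Each dyadic zone with $h \leq 2^{-j} \leq 1$ then contributes $O(1)$, and so does the rest of the sphere.
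\end{proof}

\subsection{Thresholds of two waves}

The energy of two waves with total frequency $\xi \neq 0$ is
\begin{equation*}
\Phi_{ij} (\xi , \eta ) = \lambda_i (\eta ) + \lambda_j (\xi - \eta ) .
\end{equation*}
For $\mu , h > 0$ and $\tau \in \R$, consider
\begin{equation*}
\Omega = \big\{ \eta ; \ \mu \leq \vert \eta \vert \leq 2 \mu , \ \vert \eta \vert \leq \vert \xi - \eta \vert , \ \vert \Phi_{ij} (\xi , \eta ) - \tau \vert \leq h \big\} .
\end{equation*}

\begin{proposition}\sl \label{two}
There is $c_0 > 0$ such that the following bounds hold uniformly in $\xi , \mu , h , \tau$.

$i)$ If $\mu \leq c_0 \vert \xi \vert$, then $\vert \Omega \vert \lesssim h \mu^2$.

$ii)$ If $\mu \geq c_0 \vert \xi \vert$, then $\vert \Omega \vert \lesssim h \mu^3 \vert \xi \vert^{-1} \ln (2 + \mu / h)$.

$iii)$ Under \eqref{H4}, the logarithm in $ii)$ can be omitted.
\end{proposition}

\begin{proof}
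By homogeneity, we can take $\mu = 1$. We write $\xi = \rho \omega$ with $\rho = \vert \xi \vert$, and $\Phi = \Phi_{ij}$.

$i)$ With $\theta = 1/\rho$, we have
\begin{equation*}
\Phi - \lambda_j (\xi ) = \lambda_i (\eta ) - \int_0^1 \eta \cdot \nabla \lambda_j ( \omega - s \theta \eta ) \, ds .
\end{equation*}
If $c_0$ is small, the right hand side is analytic in $(\eta , \omega , \theta )$ for $1 \leq \vert \eta \vert \leq 2$ and $0 \leq \theta \leq c_0$. Its Hessian $\nabla^2 \lambda_i (\eta ) + O(\theta )$ is definite on $\eta^\perp$, and Lemma \ref{level} applies.

$ii)$ Now $\rho \lesssim 1$, and $\vert \eta \vert \sim \vert \xi - \eta \vert \sim 1$ on $\Omega$. Off the axis $\R \omega$, we write
\begin{equation*}
\eta = r ( \vartheta + a \omega ) , \qquad \xi - \eta = r ( - \vartheta + b \omega ) , \qquad r = \frac{\rho}{a+b} > 0 ,
\end{equation*}
where $\vartheta$ is a unit vector of $\omega^\perp$. From cylindrical coordinates, $d\eta = \rho^{-1} r^4 \, da \, db \, d\vartheta$. On $\Omega$, we have $\< a \> \sim \< b \> \sim 1/r$. The variables separate: with $c = \tau / \rho$,
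\begin{equation*}
\Phi - \tau = r \big( \phi_1 (a) + \phi_2 (b) \big) , \quad \phi_1 (a) = \lambda_i ( \vartheta + a \omega ) - ca , \quad \phi_2 (b) = \lambda_j ( - \vartheta + b \omega ) - cb .
\end{equation*}
Let $\Omega'$ be the part of $\Omega$ where $\vert \phi_2' (b) \vert \geq \vert \phi_1' (a) \vert$, and fix $(a , \vartheta )$. The admissible $b$ satisfy $\vert b \vert \lesssim \< a \>$ and $\vert \phi_1 (a) + \phi_2 (b) \vert \lesssim h \< a \>$. Since $\phi_2'$ is monotone, they lie in two intervals on which $\pm \phi_2' \geq \vert \phi_1' (a) \vert$. Their measure is thus at most a constant times
\begin{equation*}
\min \Big( \< a \> , \frac{h \< a \>}{\vert \phi_1' (a) \vert} \Big) \leq \frac{2 h \< a \>}{\vert \phi_1' (a) \vert + h} .
\end{equation*}
Put $\omega' = ( \vartheta + a \omega ) / \< a \>$. Then $\phi_1' (a) = \omega \cdot \nabla \lambda_i (\omega' ) - c$ and $d\omega' = \< a \>^{-3} da \, d\vartheta$. Hence \eqref{S1} gives
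\begin{equation*}
\vert \Omega' \vert \lesssim \frac{h}{\rho} \int_{\SS^2} \frac{d\omega'}{\vert \omega \cdot \nabla \lambda_i (\omega' ) - c \vert + h} \lesssim \frac{h}{\rho} \ln (2 + 1/h) .
\end{equation*}
The set $\Omega \setminus \Omega'$ is estimated by exchanging the roles of $a$ and $b$.

$iii)$ We use Lemma \ref{level} on the compact set of $(\eta , \omega , \rho )$ such that $0 \leq \rho \leq 1/c_0$, $1 \leq \vert \eta \vert \leq 2$ and $\vert \rho \omega - \eta \vert \geq 1$. There are three cases.

$\bullet$ If $\lambda_i$ and $\lambda_j$ are both convex or both concave, the Hessian of $\Phi$ is definite on $\eta^\perp$. So $\vert \Omega \vert \lesssim h \lesssim h / \rho$.

$\bullet$ If they have opposite convexities and $\Sigma_i = \Sigma_j$, then $\lambda_j (\xi ) = - \lambda_i (-\xi )$. Thus $\Phi = \rho \Psi$ with
\begin{equation*}
\Psi = \rho^{-1} \big( \lambda_i (\eta ) - \lambda_i (\eta - \rho \omega ) \big) .
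\end{equation*}
This function is analytic up to $\rho = 0$, where it equals $\omega \cdot \nabla \lambda_i (\eta )$. As $\nabla \lambda_i$ is injective on $\SS^2$, its critical points are of the form $\eta = \zeta \omega$ with $\zeta (\zeta - \rho ) > 0$. The Hessian there is $- (\zeta - \rho )^{-1} \nabla^2 \lambda_i (\eta )$, which is definite on $\eta^\perp$. Lemma \ref{level}, with $h / \rho$ in place of $h$, gives $\vert \Omega \vert \lesssim h / \rho$.

$\bullet$ Assume $\Sigma_i \neq \Sigma_j$. At a critical point of $\Phi$, the vector $v = \nabla \lambda_i (\eta ) = \nabla \lambda_j (\xi - \eta )$ belongs to $\Sigma_i \cap \Sigma_j$. By \eqref{H4}, the normals $\eta$ and $\xi - \eta$ are linearly independent; in particular $\xi \neq 0$. In the basis $(\eta , \xi - \eta )$ of the plane that they span, the Hessian $\nabla^2 \lambda_i (\eta ) + \nabla^2 \lambda_j (\xi - \eta )$ is diagonal with nonzero entries.

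Suppose that there were an arc of critical points. Along it, $\Phi$ would be constant, and $\Phi = v \cdot \xi$ by Euler's identity. The vector $v$ would not be constant, because it determines the directions of $\eta$ and $\xi - \eta$, and hence $\eta$. So $v$ would describe a plane arc of $\Sigma_i \cap \Sigma_j$, which \eqref{H4} forbids. Lemma \ref{level} $b)$ now gives $\vert \Omega \vert \lesssim h \lesssim h / \rho$.
\end{proof}

\section{Proof of the linear estimates} \label{s4}

\begin{proof}[Proof of Theorem \ref{lin1}]
Write $\xi = \eta + \zeta \omega$ with $\eta \in \omega^\perp$. The trace of $e^{-it\lambda (D)} f$ on $\PP_{ct,\omega}$ has Fourier transform
\begin{equation*}
\eta \longmapsto \frac{1}{2\pi} \int_\R e^{-it ( \lambda (\eta + \zeta \omega ) - c \zeta )} \widehat f (\eta + \zeta \omega ) \, d\zeta .
\end{equation*}
For $\eta \neq 0$, the phase is convex or concave in $\zeta$. By Plancherel's theorem in $\eta$ and Lemma \ref{kato}, the quantity to be estimated is at most a constant times
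\begin{equation*}
\int_{\R^3} \frac{\< \xi \>^2 \vert \widehat f (\xi ) \vert^2}{\vert \omega \cdot \nabla \lambda (\xi ) - c \vert + 1/T} \, d\xi .
\end{equation*}
The denominator depends only on $\xi / \vert \xi \vert$, and we conclude with \eqref{S1}.
\end{proof}

The generator of dilations allows us to remove the integration in time.

\begin{proposition}\sl \label{fixed}
If $f$ and $x \cdot \nabla f$ belong to $\CY$, then for $t \geq 1$
\begin{equation*}
\big\Vert e^{-it\lambda (D)} f \big\Vert_{\CM}^2 \lesssim \frac{\ln (2+t)}{t} \Vert f \Vert_{\CY} \big( \Vert f \Vert_{\CY} + \Vert x \cdot \nabla f \Vert_{\CY} \big) .
\end{equation*}
\end{proposition}

\begin{proof}
Fix $p$ and $\omega$. For $\theta , \theta' \in [1,2]$, put $f_\theta (x) = f(x/\theta )$ and
\begin{equation*}
J(\theta , \theta' ) = \big\Vert e^{-i\theta t \lambda (D)} f_{\theta'} \big\Vert_{L^2 (\PP_{\theta p , \omega})}^2 .
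\end{equation*}
By homogeneity, $e^{-i\theta t \lambda (D)} f_\theta = ( e^{-it\lambda (D)} f )_\theta$, so that $J(\theta , \theta ) = \theta^2 J(1,1)$. The map $\theta' \mapsto f_{\theta'}$ is $C^1$ with values in $H^1$, and its derivative is $- (x \cdot \nabla f)_{\theta'} / \theta'$. Therefore
\begin{equation*}
J(1,1) \leq \int_1^2 J(\theta , \theta ) \, d\theta \leq \int_1^2 \int_1^2 \big( J + \vert \partial_{\theta'} J \vert \big) (\theta , \theta' ) \, d\theta \, d\theta' .
\end{equation*}
For fixed $\theta'$, we take $\theta t \in [t , 2t]$ as the time variable, use the Cauchy--Schwarz inequality, and apply Theorem \ref{lin1} with $c = p/t$ to $f_{\theta'}$ and $(x \cdot \nabla f)_{\theta'}$. The result follows, since these dilations are uniformly bounded on $\CY$.
\end{proof}

After a linear change of unknown, we can assume from now on that $A_0 (0) = I$. Then $A(\xi )$ is symmetric. Let $\Pi_k (\xi )$ be the orthogonal projection onto $\ker ( A(\xi ) - \lambda_k (\xi ) )$ if $\lambda_k (\xi ) \neq \lambda_j (\xi )$ for all $j<k$, and let $\Pi_k (\xi ) = 0$ otherwise. These matrices are bounded, measurable and positively homogeneous of degree zero. By \eqref{H3},
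\begin{equation} \label{proj}
\Pi_k A = A \Pi_k = \lambda_k \Pi_k \qquad \text{and} \qquad \sum_k \Pi_k (\xi ) = I \text{ on } \ker \CC (\xi ) .
\end{equation}
We will need the following formulas for $u \in C_0^\infty (\R^3 )$ (see \cite{He}):
\begin{gather}
\CR ( \partial_j u) = \omega_j \partial_p \CR u , \qquad \CR ( x \cdot \nabla u) = ( p \partial_p - 2 ) \CR u , \label{rad1} \\
\widehat u (\rho \omega ) = \int_\R e^{-i\rho p} \CR u (p,\omega ) \, dp , \qquad u(x) = - \frac{1}{8\pi^2} \int_{\SS^2} \partial_p^2 \CR u ( x \cdot \omega , \omega ) \, d\omega . \label{rad2}
\end{gather}
In the next proof, $S$ provides decay away from each characteristic plane. This is an analogue for the Radon transform of the weighted estimates of Klainerman and Sideris \cite{KS}.

\begin{proposition}\sl \label{sob}
Let $t \geq 1$, and let $u \in C_0^\infty (\R^3 )$ be supported in $\vert x \vert \leq 2Rt$, with $\CC (\partial ) u = 0$. Put $v = x \cdot \nabla u - t A(\partial ) u$ and
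\begin{equation*}
Z = \sum_{\vert \alpha \vert \leq 3} \Vert \partial^\alpha u \Vert_{\CR} + \sum_{\vert \alpha \vert \leq 2} \Vert \partial^\alpha v \Vert_{\CR} .
\end{equation*}
Then $t \Vert u \Vert_{L^\infty} + t^{1/2} \Vert u \Vert_{\CM} \lesssim Z \ln^2 (2+t)$.
\end{proposition}

\begin{proof}
We have $\CC (\omega ) \partial_p \CR u = 0$, and hence $\CC (\omega ) \CR u = 0$ because the support is compact. By \eqref{proj},
\begin{equation*}
\CR u (p,\omega ) = \sum_k g_k \big( p - t \lambda_k (\omega ) , \omega \big) , \quad \text{where} \quad g_k (s,\omega ) = \Pi_k (\omega ) \CR u \big( s + t \lambda_k (\omega ) , \omega \big) .
\end{equation*}
The $g_k$ are supported in $\vert s \vert \lesssim t$, and $\vert \partial_s^j g_k \vert \lesssim Z$ for $0 \leq j \leq 3$. From \eqref{rad1}, we get $\CR v = ( p - t A(\omega ) ) \partial_p \CR u - 2 \CR u$, so that
\begin{equation*}
s \partial_s g_k = 2 g_k + \Pi_k (\omega ) \CR v \big( s + t \lambda_k (\omega ) , \omega \big) .
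\end{equation*}
Differentiating this identity at most twice, we obtain
\begin{equation} \label{gk}
\vert g_k \vert \lesssim Z \qquad \text{and} \qquad \vert \partial_s^j g_k \vert \lesssim Z \< s \>^{-1} \quad \text{for } j = 1,2,3 .
\end{equation}

$\bullet$ For $\vert x \vert \leq 2Rt$, the inversion formula and \eqref{S2}, with $y = x/t$ and $h = 1/t$, give
\begin{equation*}
\vert u(x) \vert \lesssim Z \sum_k \int_{\SS^2} \frac{d\omega}{\< x \cdot \omega - t \lambda_k (\omega ) \>} \lesssim Z \, \frac{\ln (2+t)}{t} .
\end{equation*}

$\bullet$ Let $(\chi_\sigma )$, $\sigma = 1,2,4, \ldots$, be a dyadic partition of unity on $\R$, with $\< s \> \sim \sigma$ on the support of $\chi_\sigma$ and $\vert \partial^j \chi_\sigma \vert \lesssim \sigma^{-j}$. Put $g_{k,\sigma} = \chi_\sigma (s) g_k$, and define $f_{k,\sigma}$ by
\begin{equation*}
\widehat{f_{k,\sigma}} (\rho \omega ) = \int_\R e^{-i\rho s} g_{k,\sigma} (s,\omega ) \, ds , \qquad \rho > 0 .
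\end{equation*}
By \eqref{rad2}, $u = \sum_{k,\sigma} e^{-it\lambda_k (D)} f_{k,\sigma}$, and this sum has $O( \ln (2+t))$ nonzero terms. The estimates \eqref{gk} imply $\vert \partial_s^j g_{k,\sigma} \vert \lesssim Z / \sigma$ for $j=1,2,3$. By Plancherel's theorem in $s$,
\begin{equation*}
\Vert f_{k,\sigma} \Vert_{\CY}^2 \lesssim \sup_\omega \int_\R \big( \vert \partial_s g_{k,\sigma} \vert^2 + \vert \partial_s^2 g_{k,\sigma} \vert^2 \big) \, ds \lesssim Z^2 \sigma^{-1} .
\end{equation*}
In the same correspondence, $x \cdot \nabla f_{k,\sigma}$ comes from $( s \partial_s - 2 ) g_{k,\sigma}$, whose first two derivatives are $O(Z)$. Thus $\Vert x \cdot \nabla f_{k,\sigma} \Vert_{\CY}^2 \lesssim Z^2 \sigma$. The powers of $\sigma$ cancel in Proposition \ref{fixed}, which yields
\begin{equation*}
\big\Vert e^{-it\lambda_k (D)} f_{k,\sigma} \big\Vert_{\CM} \lesssim Z t^{-1/2} \ln^{1/2} (2+t) .
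\end{equation*}
It remains to sum over $k$ and $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lin2}]
Let $W = \Gamma^\beta U$ with $\beta = (\alpha , k)$ and $\vert \beta \vert \leq 3$. Since $LS = (S+1)L$, we have $LW = \partial^\alpha (S+1)^k F$. By \eqref{rad1},
\begin{equation*}
\big( \partial_t + A(\omega ) \partial_p \big) \CR W = \CR (LW) .
\end{equation*}
In an orthonormal basis of eigenvectors of $A(\omega )$, these are $n$ scalar transport equations. Hence
\begin{equation*}
\Vert W(t) \Vert_{\CR} \lesssim \Vert W(0) \Vert_{\CR} + \int_0^t \Vert LW(s) \Vert_{\CR} \, ds .
\end{equation*}
We conclude by applying Proposition \ref{sob} to $u = U(t)$, for which $v = SU(t) - t F(t)$.
\end{proof}

\section{Proof of the nonlinear results} \label{s5}

We rely on the classical local theory (see \cite[Chapter 2]{Ma}). Under \eqref{H1}, small data $U_0 \in C_0^\infty$ give a unique smooth solution on a maximal interval $[0,T^* [$. It can be continued as long as it stays small in $W^{1,\infty}$. By finite speed of propagation it is supported in $\vert x \vert \leq R \< t \>$ for a fixed $R$, and by \eqref{H2} it satisfies $\CC (\partial ) U = 0$. Finally, if $N \geq 3$ and $\Vert U_0 \Vert_{H^N} \leq \delta$ with $\delta$ small, then $T^* > e$ and
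\begin{equation} \label{local}
\Vert \partial_{t,x}^\gamma U(t) \Vert_{L^2} \lesssim \delta \qquad \text{for } 0 \leq t \leq e , \ \vert \gamma \vert \leq N .
\end{equation}

\subsection{Quasilinear systems}

Let $N = 32 \kappa + 2$ and $\nu = 1 / (8 \kappa ) = 4 / (N-2)$. For $T < T^*$, define
\begin{align*}
E(T) &= \sup_{0 \leq t \leq T} \sum_{\vert \beta \vert \leq N} \Vert \Gamma^\beta U(t) \Vert_{L^2} , \\
M(T) &= \sup_{0 \leq t \leq T} \< t \>^{-\nu} \big( \< t \> \Vert U(t) \Vert_{L^\infty} + \< t \>^{1/2} \Vert U(t) \Vert_{\CM} \big) .
\end{align*}
These functions are continuous. By \eqref{local} and the support property, $E(e) + M(e) \lesssim \delta$. In the next two lemmas we assume that
\begin{equation} \label{boot}
T \geq e \qquad \text{and} \qquad E(T) + M(T) \leq \varepsilon ,
\end{equation}
with $\varepsilon$ small. The constants may depend on $\kappa$, but not on $T$, $\varepsilon$ or $\delta$.

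For $e \leq t \leq T$, it is convenient to introduce
\begin{equation*}
V_t (\tau , y) = U ( e^\tau t , e^\tau y ) , \qquad (\tau , y) \in {\mathcal S} = [-1,0] \times \R^3 .
\end{equation*}
In these variables, $S = \partial_\tau$ and $\partial_x = e^{-\tau} \partial_y$. The $\Gamma^\beta$ therefore behave like ordinary derivatives on a fixed slab.

\begin{lemma}\sl \label{interp}
For $\vert \beta \vert \leq 4$ and $0 \leq t \leq T$,
\begin{equation*}
\< t \> \Vert \Gamma^\beta U(t) \Vert_{L^\infty} + \< t \>^{1/2} \Vert \Gamma^\beta U(t) \Vert_{\CM} \lesssim \varepsilon \< t \>^{2\nu} .
\end{equation*}
\end{lemma}

\begin{proof}
Let $(X , a)$ be $(L^\infty , 1 - \nu )$ or $(\CM , 1/2 - \nu )$. In both cases $\Vert u \Vert_X \lesssim \Vert u \Vert_{H^2}$, which settles the range $t \leq e$.

Let $t \geq e$, and let $\Theta$ be a linear form of norm at most one for $\Vert \cdot \Vert_X$. Consider on ${\mathcal S}$ the function $g(\tau , z) = \Theta ( V_t (\tau , \cdot + z) )$. The norm of $X$ is invariant under translations, and the dilations by $e^\tau$ are uniformly bounded. So \eqref{boot} gives $\Vert g \Vert_{C^0} \lesssim \varepsilon t^{-a}$ and $\Vert g \Vert_{C^{N-2}} \lesssim \varepsilon$. By the interpolation inequality for derivatives,
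\begin{equation*}
\Vert g \Vert_{C^4} \lesssim \Vert g \Vert_{C^0}^{1-\nu} \Vert g \Vert_{C^{N-2}}^{\nu} \lesssim \varepsilon t^{-a+\nu} .
\end{equation*}
We evaluate the derivatives of $g$ at $(0,0)$ and take the supremum over $\Theta$.
\end{proof}

\begin{lemma}\sl \label{improve}
We have $E(T) + M(T) \lesssim \delta + \varepsilon^2 T^{4\nu}$.
\end{lemma}

\begin{proof}
$\bullet$ We begin with $M$. The solution satisfies $LU = F$, with
\begin{equation*}
F = Q(U) - \sum_j \big( A_j (U) - A_j (0) \big) \partial_j U .
\end{equation*}
The $\Gamma^{\gamma} U$ with $\vert \gamma \vert \leq 4$ are bounded, and $F$ vanishes to second order. For $\vert \beta \vert \leq 3$, the chain rule then gives the pointwise bound $\vert \Gamma^\beta F \vert \lesssim \sum_{\vert \gamma \vert \leq 4} \vert \Gamma^\gamma U \vert^2$. By \eqref{prod} and Lemma \ref{interp},
\begin{equation*}
\Vert \Gamma^\beta F(t) \Vert_{\CR} \lesssim \varepsilon^2 \< t \>^{-1+4\nu} .
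\end{equation*}
Moreover, $\Vert \Gamma^\beta U(0) \Vert_{\CR} \lesssim \delta$, since $U_0$ is supported in the unit ball. Theorem \ref{lin2} for $t \geq 1$, and \eqref{local} for $t \leq 1$, yield $M(T) \lesssim \delta + \varepsilon^2 T^{4\nu}$.

$\bullet$ We now bound $E$. Let $W = \partial^\alpha S^k U$ with $\vert \alpha \vert + k \leq N$, and put $P = \partial^\alpha (S+1)^k$. We have $P \partial U = \partial W$ for each of the derivatives $\partial = \partial_t , \partial_j$. Thus
\begin{equation*}
\partial_t W + \sum_j A_j (U) \partial_j W = G , \qquad G = P Q(U) - \sum_j [ P , A_j (U) ] \partial_j U .
\end{equation*}
On the slab ${\mathcal S}$, the operator $P$ has order at most $N$ and smooth coefficients depending only on $\tau$. We use Moser's product and composition estimates, together with
\begin{equation*}
\big\Vert [ \partial^\gamma , f ] g \big\Vert_{L^2} \lesssim \Vert f \Vert_{W^{1,\infty}} \Vert g \Vert_{H^{N-1}} + \Vert f \Vert_{H^N} \Vert g \Vert_{L^\infty} , \qquad \vert \gamma \vert \leq N
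\end{equation*}
(see \cite[Chapter 2]{Ma}; these pass from $\R^4$ to ${\mathcal S}$ by extension). We take $f = A_j (V_t ) - A_j (0)$ and $g = e^{-\tau} \partial_{y_j} V_t$. For $e \leq t \leq T$, Lemma \ref{interp} then gives
\begin{equation*}
\int_{t/e}^t \Vert G(s) \Vert_{L^2} \, ds \lesssim t \Vert V_t \Vert_{W^{1,\infty} ({\mathcal S})} \Vert V_t \Vert_{H^N ({\mathcal S})} \lesssim \varepsilon^2 t^{2\nu} .
\end{equation*}
Summing over $t = T , T/e , T/e^2 , \ldots$, we get $\int_e^T \Vert G \Vert_{L^2} \, ds \lesssim \varepsilon^2 T^{2\nu}$. The energy inequality for $\int A_0 (U) W \cdot W \, dx$ reads
\begin{equation*}
\Vert W(t) \Vert_{L^2} \lesssim \Vert W(e) \Vert_{L^2} + \int_e^t \big( \Vert U \Vert_{W^{1,\infty}} \Vert W \Vert_{L^2} + \Vert G \Vert_{L^2} \big) \, ds .
\end{equation*}
By Lemma \ref{interp} and \eqref{local}, it follows that $E(T) \lesssim \delta + \varepsilon^2 T^{2\nu}$.
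\end{proof}

\begin{proof}[Proof of Theorem \ref{main} $i)$]
Let $C$ be larger than the constant of Lemma \ref{improve} and such that $E(e) + M(e) \leq C \delta$. Put $\varepsilon = 4 C \delta$. If $T \leq \delta^{-\kappa}$, then $T^{4\nu} \leq \delta^{-1/2}$. For such $T < T^*$ and for $\delta$ small, \eqref{boot} therefore implies
\begin{equation*}
E(T) + M(T) \leq C \big( \delta + 16 C^2 \delta^{3/2} \big) \leq \varepsilon / 2 .
\end{equation*}
By continuity, this bound holds for all $T < \min ( T^* , \delta^{-\kappa} )$. In particular $U$ stays small in $W^{1,\infty}$, and so $T^* > \delta^{-\kappa}$.
\end{proof}

\subsection{Semilinear systems}

The interpolation in Lemma \ref{interp} costs a small power of $t$. For semilinear systems we avoid it by iterating in a space defined by a pointwise majorant of the Fourier transform. Norms of this kind appear in the work of Le Jan and Sznitman \cite{LS} on the Navier--Stokes equations, and Fourier--Lebesgue spaces adapted to the light cone were used by Gr\"unrock \cite{Gr} in the local theory of quadratic wave equations.

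Let $T \geq e$, $h = 1/T$ and $\ell = \ln T$. Put $\gamma = 0$ if \eqref{H4} holds and $\gamma = 1$ otherwise. All the constants below are independent of $T$. Define
\begin{equation*}
m(\xi ) = \frac{1}{\vert \xi \vert \< \xi \>^3} , \qquad w_0 (\tau ) = \frac{T}{1 + T^2 \tau^2} , \qquad w_1 (\tau ) = \frac{1}{( \vert \tau \vert + h ) \< \tau \>} , \qquad w = w_0 + \frac{w_1}{\ell} .
\end{equation*}
The functions $w_0$ and $w_1$ are even, decrease with $\vert \tau \vert$, and satisfy $w_i (\tau / 2) \leq 4 w_i (\tau )$. Moreover, $\Vert w_0 \Vert_{L^1} = \pi$ and $\Vert w_1 \Vert_{L^1} \lesssim \ell$. In a convolution at $\tau$, one of the two arguments has modulus at least $\vert \tau \vert / 2$. This gives
\begin{equation} \label{conv}
w_0 * w_1 \lesssim w_1 + \ell w_0 = \ell w \qquad \text{and} \qquad w * w \lesssim w .
\end{equation}
Note also that $\Vert w \Vert_{L^1} \lesssim 1$, that $w(\tau ) \lesssim \tau^{-2}$ for $\vert \tau \vert \geq 1$, and that $w(\tau ) \sim w(\tau' )$ for $\vert \tau - \tau' \vert \leq h$.

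Let $\widetilde U$ denote the Fourier transform in $(t,x)$, and let $\CX$ be the Banach space of functions $U : \R^{1+3} \to \R^n$ such that
\begin{equation*}
\Vert U \Vert_{\CX} = \mathop{\rm ess\,sup}_{\tau , \xi} \frac{\vert \widetilde U (\tau , \xi ) \vert}{m(\xi ) \sum_k w( \tau + \lambda_k (\xi ) )} < \infty .
\end{equation*}
Since $m \in L^1 \cap L^2$, the space $\CX$ embeds in $C ( \R ; L^2 \cap L^\infty )$. We write $Q(U,V)$ for the symmetric bilinear form associated with $Q$.

\begin{lemma}\sl \label{bil}
If $\Vert U \Vert_{\CX} , \Vert V \Vert_{\CX} \leq 1$ and $F = Q(U,V)$, then
\begin{equation*}
\vert \widetilde F (\tau , \xi ) \vert \lesssim \ell^\gamma m(\xi ) \sum_j \< \tau + \lambda_j (\xi ) \>^{-1} .
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{conv} and the symmetry $\eta \leftrightarrow \xi - \eta$,
\begin{equation*}
\vert \widetilde F (\tau , \xi ) \vert \lesssim \sum_{i,j} \int_{\vert \eta \vert \leq \vert \xi - \eta \vert} m(\eta ) m(\xi - \eta ) w \big( \tau + \Phi_{ij} (\xi , \eta ) \big) \, d\eta .
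\end{equation*}
On the domain of integration, $\vert \xi - \eta \vert \geq \vert \xi \vert / 2$, so that $m(\xi - \eta ) \lesssim m(\xi )$. Fix $i,j$ and put $s = \tau + \lambda_j (\xi )$. Since the $\lambda_k$ are Lipschitz, $\vert \tau + \Phi_{ij} - s \vert \leq C_1 \vert \eta \vert$ for some $C_1$.

$\bullet$ Where $\vert s \vert \geq ( 2 C_1 + 2 ) \< \eta \>$, we have $w(\tau + \Phi_{ij} ) \lesssim \< s \>^{-2}$. As $m \in L^1$, this region contributes $O( m(\xi ) \< s \>^{-2} )$.

$\bullet$ Elsewhere, $1 \lesssim \< \eta \> / \< s \>$. We also have
\begin{equation*}
w( \tau + \Phi_{ij} ) \lesssim \frac{1}{h} \int_{\vert \tau + \Phi_{ij} - \tau' \vert \leq h} w(\tau' ) \, d\tau' .
\end{equation*}
Since $\Vert w \Vert_{L^1} \lesssim 1$, this region contributes at most a constant times
\begin{equation*}
\frac{1}{\< s \>} \sum_{\mu \in 2^{\mathbb Z}} \sup \frac{1}{h} \int_\Omega \< \eta \> m(\eta ) m(\xi - \eta ) \, d\eta .
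\end{equation*}
Here $\Omega$ is the set of Proposition \ref{two}, and the supremum is over the energy level in its definition. For $\mu \leq c_0 \vert \xi \vert$, that proposition bounds the term of index $\mu$ by a constant times $\mu \< \mu \>^{-2} m(\xi )$. For $\mu > c_0 \vert \xi \vert$, it gives the bound
\begin{equation*}
\mu^{-2} \< \mu \>^{-5} \frac{\mu^3}{\vert \xi \vert} \ln^\gamma (2 + \mu T) \lesssim \ell^\gamma m(\xi ) \, \mu \< \mu \>^{-2} \ln (2 + \mu ) .
\end{equation*}
Both series converge.
\end{proof}

Fix a real function $\psi \in C_0^\infty (\R )$ equal to $1$ on $[0,1]$, and set
\begin{equation*}
{\mathcal B} (U,V) (t) = \psi (t/T) \int_0^t e^{-i(t-t')A(D)} Q(U,V) (t') \, dt' .
\end{equation*}

\begin{lemma}\sl \label{duh}
We have $\Vert {\mathcal B} (U,V) \Vert_{\CX} \lesssim \ell^{1+\gamma} \Vert U \Vert_{\CX} \Vert V \Vert_{\CX}$.
\end{lemma}

\begin{proof}
We may assume that both norms are at most one. Separating the linear and the quadratic terms in \eqref{H2} and polarizing, we see that $Q$ takes its values in $\ker \CC (\xi )$ for every $\xi$. So $F = Q(U,V)$ satisfies $\widetilde F = \sum_k \Pi_k \widetilde F$ by \eqref{proj}. With $\lambda_k = \lambda_k (\xi )$, a direct computation gives
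\begin{equation*}
\widetilde{{\mathcal B} (U,V)} (\tau , \xi ) = \frac{1}{2\pi} \sum_k \int_\R T \, \frac{\widehat \psi ( T (\tau - \tau' ) ) - \widehat \psi ( T (\tau + \lambda_k ) )}{i ( \tau' + \lambda_k )} \, \Pi_k \widetilde F (\tau' , \xi ) \, d\tau' .
\end{equation*}
The scalar kernel is bounded by a constant times
\begin{equation*}
\frac{w_0 (\tau - \tau' ) + w_0 (\tau + \lambda_k )}{\vert \tau' + \lambda_k \vert + h} ,
\end{equation*}
where we use the mean value theorem when $\vert \tau' + \lambda_k \vert \leq h$. Replacing the larger of $\vert \tau' + \lambda_k \vert$ and $\vert \tau' + \lambda_j \vert$ by the smaller, we also find
\begin{equation*}
\frac{1}{( \vert \tau' + \lambda_k \vert + h ) \< \tau' + \lambda_j \>} \leq w_1 ( \tau' + \lambda_k ) + w_1 ( \tau' + \lambda_j ) .
\end{equation*}
Lemma \ref{bil} now yields
\begin{equation*}
\big\vert \widetilde{{\mathcal B} (U,V)} (\tau , \xi ) \big\vert \lesssim \ell^\gamma m(\xi ) \sum_k ( w_0 * w_1 + \ell w_0 ) ( \tau + \lambda_k ) ,
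\end{equation*}
and we conclude with \eqref{conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} $ii)$ and $iii)$]
The assumptions on $U_0$ give $\vert \widehat{U_0} \vert \lesssim \delta \< \xi \>^{-4} \leq \delta m$ and $\widehat{U_0} = \sum_k \Pi_k \widehat{U_0}$. Hence $U^0 = \psi (t/T) e^{-itA(D)} U_0$ satisfies $\Vert U^0 \Vert_{\CX} \lesssim \delta$. By Lemma \ref{duh}, the map $V \mapsto U^0 + {\mathcal B} (V,V)$ is a contraction of a ball of radius $O(\delta )$ in $\CX$, provided that $\delta \ell^{1+\gamma}$ is small enough. This is the case for
\begin{equation*}
T = \exp \big( c \delta^{-1/(1+\gamma )} \big)
\end{equation*}
with $c$ small, and $T \geq e$ when $\delta$ is small.

On $[0,T]$, the fixed point is a solution of Duhamel's formula for \eqref{NL} in $C([0,T] ; L^2 \cap L^\infty )$. By Gronwall's lemma in $L^2$, it coincides with the smooth solution $U$ on the common interval of existence. Thus $U$ is bounded there. For a semilinear system, $\frac{d}{dt} \Vert U \Vert_{H^k} \lesssim_k \Vert U \Vert_{L^\infty} \Vert U \Vert_{H^k}$ for every $k$. All Sobolev norms therefore remain bounded, and $U$ extends smoothly to $[0,T]$.
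\end{proof}

\appendix

\section{Examples} \label{app}

\subsection{Uniaxial crystal optics}

Consider Maxwell's equations
\begin{equation*}
\partial_t {\bf D} = \mathop{\rm curl} {\bf H} , \qquad \partial_t {\bf B} = - \mathop{\rm curl} {\bf E} , \qquad ( {\bf E} , {\bf H} ) = \nabla {\mathcal W} ( {\bf D} , {\bf B} ) ,
\end{equation*}
with the constraint $\mathop{\rm div} {\bf D} = \mathop{\rm div} {\bf B} = 0$. The energy density ${\mathcal W}$ is smooth, and its Taylor expansion begins with $\frac12 ( {\bf D} \cdot \epsilon^{-1} {\bf D} + \vert {\bf B} \vert^2 )$, where $\epsilon = \mathop{\rm diag} ( \epsilon_o , \epsilon_o , \epsilon_e ) > 0$. For $U = ( {\bf D} , {\bf B} )$, hypothesis \eqref{H1} holds with $A_0 = \nabla^2 {\mathcal W}$, and \eqref{H2} follows from $\mathop{\rm div} \mathop{\rm curl} = 0$. The space $\ker \CC (\xi )$ is the range of the diagonalizable matrix $A(\xi )$, whose nonzero eigenvalues are
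\begin{equation*}
\pm \epsilon_o^{-1/2} \vert \xi \vert \qquad \text{and} \qquad \pm \big( \epsilon_e^{-1} ( \xi_1^2 + \xi_2^2 ) + \epsilon_o^{-1} \xi_3^2 \big)^{1/2} .
\end{equation*}
So \eqref{H3} holds as well.

\subsection{Second order systems}

Let $u = (u^a )$ solve
\begin{equation*}
\partial_t^2 u^a - \sum_{b,i,j} G_{ij}^{ab} (U) \partial_i \partial_j u^b = Q^a (U) , \qquad U = ( \partial_t u , \nabla u ) ,
\end{equation*}
where $G_{ij}^{ab} = G_{ji}^{ba}$ and $G(0)$ is positive definite as a quadratic form in $\nabla u$. The first order system for $U$ satisfies \eqref{H1} with $A_0 = \mathop{\rm diag} ( I , G(U) )$. It satisfies \eqref{H2} for the constraint $\mathop{\rm curl} \nabla u^a = 0$. On $\ker \CC (\xi )$, the matrix $A(\xi )$ is diagonalizable, and its eigenvalues are the square roots, with both signs, of those of the acoustic matrix $( \sum_{i,j} G_{ij}^{ab} (0) \xi_i \xi_j )_{a,b}$.

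$\bullet$ Suppose that the acoustic matrix is diagonal, with entries $\xi \cdot G_a \xi$. Then \eqref{H3} holds, and the wave surfaces are the ellipsoids $v \cdot G_a^{-1} v = 1$. Hypothesis \eqref{H4} holds if, whenever $G_a \neq G_b$, the eigenvalues of $G_a^{-1} G_b$ are simple and different from $1$.

Indeed, after a linear change of variables the two surfaces are $\vert v \vert^2 = 1$ and $v \cdot K v = 1$, where $K$ is symmetric with the same spectral property. A point of tangency would satisfy $Kv = v$. If the intersection had an arc in a plane $v \cdot \xi = c$, the two plane sections would coincide. We would then have
\begin{equation*}
v \cdot K v - 1 = \theta ( \vert v \vert^2 - 1 ) + ( v \cdot \xi - c ) ( v \cdot \xi' - c' )
\end{equation*}
for some $\theta , \xi' , c'$, and the linear terms give $c \xi' + c' \xi = 0$. If $c \neq 0$, then $K - \theta$ has rank at most one. If $c = 0$, then $\theta = 1$ and $K-1$ has rank at most two. Both cases are excluded.

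$\bullet$ In hyperelasticity with an unstressed reference state, $G$ is the Hessian of the stored energy. We assume that the elasticity tensor is positive definite on symmetric matrices. Adding a small positive multiple of the null Lagrangian $( \mathop{\rm tr} \nabla u )^2 - \mathop{\rm tr} ( (\nabla u)^2 )$ does not change the equation and makes $G(0)$ positive definite. For a hexagonal medium, with Voigt constants $c_{ij}$ and $r^2 = \xi_1^2 + \xi_2^2$, the eigenvalues of the acoustic matrix are $c_{66} r^2 + c_{44} \xi_3^2$ and
\begin{equation*}
\tfrac12 \big( ( c_{11} + c_{44} ) r^2 + ( c_{33} + c_{44} ) \xi_3^2 \pm \sqrt{\Delta} \big) ,
\end{equation*}
where
\begin{equation*}
\Delta = \big( ( c_{11} - c_{44} ) r^2 - ( c_{33} - c_{44} ) \xi_3^2 \big)^2 + 4 ( c_{13} + c_{44} )^2 r^2 \xi_3^2 .
\end{equation*}
In the isotropic case, $\Delta = ( c_{11} - c_{44} )^2 \vert \xi \vert^4$ is positive for $\xi \neq 0$. For all hexagonal media close to an isotropic one, the three speeds are therefore analytic and $C^2$ close to multiples of $\vert \xi \vert$ on the sphere. Hence \eqref{H3} holds.

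\begin{thebibliography}{99}

\bibitem{An} J. Anderson, \emph{Global stability for a nonlinear system of anisotropic wave equations}, arXiv:2104.11001.

\bibitem{BH} J.-F. Bony and D. H\"afner, \emph{The semilinear wave equation on asymptotically Euclidean manifolds}, Comm. Partial Differential Equations \textbf{35} (2010), 23--67.

\bibitem{Gr} A. Gr\"unrock, \emph{On the wave equation with quadratic nonlinearities in three space dimensions}, J. Hyperbolic Differ. Equ. \textbf{8} (2011), 1--8.

\bibitem{He} S. Helgason, \emph{The Radon transform}, second ed., Birkh\"auser, 1999.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{Jo81} F. John, \emph{Blow-up for quasilinear wave equations in three space dimensions}, Comm. Pure Appl. Math. \textbf{34} (1981), 29--51.

\bibitem{Jo83} F. John, \emph{Lower bounds for the life span of solutions of nonlinear wave equations in three dimensions}, Comm. Pure Appl. Math. \textbf{36} (1983), 1--35.

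\bibitem{Jo88} F. John, \emph{Almost global existence of elastic waves of finite amplitude arising from small initial disturbances}, Comm. Pure Appl. Math. \textbf{41} (1988), 615--666.

\bibitem{JK} F. John and S. Klainerman, \emph{Almost global existence to nonlinear wave equations in three space dimensions}, Comm. Pure Appl. Math. \textbf{37} (1984), 443--455.

\bibitem{Ka} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966), 258--279.

\bibitem{KSS} M. Keel, H. Smith and C. Sogge, \emph{Almost global existence for some semilinear wave equations}, J. Anal. Math. \textbf{87} (2002), 265--279.

\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, \emph{Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. \textbf{40} (1991), 33--69.

\bibitem{KP} S. Klainerman and G. Ponce, \emph{Global, small amplitude solutions to nonlinear evolution equations}, Comm. Pure Appl. Math. \textbf{36} (1983), 133--141.

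\bibitem{KS} S. Klainerman and T. Sideris, \emph{On almost global existence for nonrelativistic wave equations in 3D}, Comm. Pure Appl. Math. \textbf{49} (1996), 307--321.

\bibitem{KW} S. Klainerman and X. Wang, \emph{Decay estimates of wave equations in un-isotropic media}, arXiv:2508.12049.

\bibitem{LS} Y. Le Jan and A.-S. Sznitman, \emph{Stochastic cascades and 3-dimensional Navier--Stokes equations}, Probab. Theory Related Fields \textbf{109} (1997), 343--366.

\bibitem{Li} O. Liess, \emph{Global existence for the nonlinear equations of crystal optics}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1989), no. 5, 1--11.

\bibitem{Ma} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.

\bibitem{Mo} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. \textbf{78} (1981), 391--408.

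\bibitem{Wa} X. Wang, \emph{Global solution of 3D anisotropic wave equations with the same speed in one direction}, arXiv:2303.03973.

\bibitem{Zh} Y. Zhou, \emph{Blow up of solutions to the Cauchy problem for nonlinear wave equations}, Chinese Ann. Math. Ser. B \textbf{22} (2001), 275--280.

\end{thebibliography}

\end{document}
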